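\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\begin{document}

\title{Self-organized criticality and absorbing states:
Equality of the critical densities in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alava, Laurson, Vespignani and Zapperi [Phys. Rev. E {\bf 77}, 048101
(2008)] argued that a slowly driven sandpile is governed by its
absorbing state transition, however the dissipation scales with the
system size $L$. We prove that the stationary density converges to the
critical density of that transition. The proof covers the Manna model
and activated random walks in {\em every} dimension, with open
boundaries or with bulk dissipation $L^{-\kappa}$ for any $\kappa>0$.
\end{abstract}

\maketitle

In a Comment on work by Pruessner and Peters \cite{PP}, Alava {\em et
al.} considered slowly driven sandpiles with bulk dissipation
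$\epsilon\sim L^{-\kappa}$ \cite{ALVZ}. They concluded that the
self-organized state is controlled by the absorbing state transition
for every $\kappa$. Their evidence was a scaling argument and
simulations of the two-dimensional Manna model at $\kappa=1$ and $3$.
The argument assumes that the pile reaches the critical point of the
conservative model. Here we prove that its density does, for all
$\kappa>0$ and in all dimensions. We also show that the cutoff law
proposed in Ref.~\cite{ALVZ} cannot hold for all $\kappa$.

The usual picture is that a pile below the critical density $\zeta_c$
accumulates grains, while one above $\zeta_c$ stays active and loses
them \cite{DMVZ}. The resulting prediction, that the stationary density
tends to $\zeta_c$, is called the density conjecture. It does not follow
from the balance of driving and dissipation: for the deterministic
sandpile it is false on several graphs, and numerically false on the
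square lattice \cite{FLW}. Hoffman, Johnson and Junge proved it for
activated random walks (ARW) in one dimension with open boundaries, with
exponential error bounds \cite{HJJ}. A second proof \cite{Forien} and
local versions \cite{JJM} are also one-dimensional, and there are results
on the complete graph \cite{complete}. To our knowledge the conjecture
has remained open for ARW in $d\ge2$, and for the Manna model in every
$d$ (see Refs.~\cite{LS,CKSU}). In both models $0<\zeta_c<1$
\cite{RS,nontrivial}.

We denote by $z(x)$ the number of grains at site $x$. In the Manna model
a site with $z\ge2$ topples by sending two grains to independent,
uniformly chosen neighbors. In ARW active grains perform simple random
walks at rate one, and a lone grain falls asleep at rate
$\lambda\in(0,\infty)$ until another arrives. The driven system lives on
a cube of side $L$ with open boundaries and $\epsilon=0$, or on a torus
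of side $L$ where each displaced grain is lost with probability
$\epsilon$. Whenever activity stops, a grain is added at a uniformly
chosen site. For both models and every $d\ge1$ we prove the following.

(I) {\em There is a number $\zeta_c$ with the following property. Start
the conservative model on $\mathbb Z^d$ from independent, identically
distributed heights with mean $\zeta$, a finite exponential moment, and
$\Pr(z\ge2)>0$. Then the probability of fixation, meaning that every site
emits finitely many grains, is one for $\zeta<\zeta_c$ and zero for
$\zeta>\zeta_c$.}

(II) {\em Let $\zeta_L$ be the number of grains per site in the
stationary driven system, on the open cube or on a torus with
$\epsilon\ge\exp(-L^{1/20})$. For every $a>0$ there are $C,c>0$,
independent of $L$ and $\epsilon$, such that}
\begin{equation}
\Pr(|\zeta_L-\zeta_c|>a)\le C\exp(-c\,m^{1/10}),\qquad
m=\min(L,\epsilon^{-1/2}).
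\label{main}
\end{equation}

Poisson heights are included in (I), so $\zeta_c$ is the usual critical
density. For ARW, (I) is already known in greater generality \cite{RSZ}.
Statement (II) covers every $\kappa>0$, as well as the limit
$L\to\infty$ followed by $\epsilon\to0$.

The proof treats the number of grains emitted by each site as the height
of an interface. Steps (A)--(C) give a threshold $\zeta_*$ above which a
box fails to pin an interface of prescribed shape with probability
bounded away from zero. Steps (D)--(F) show that, at a suitable scale,
the interface has too few possible shapes to avoid these failures. We
borrow the coupling of initial states by forced moves from
Ref.~\cite{RSZ}, and the gluing of local barriers from Ref.~\cite{DDS}.
Finite-size criteria for depinning appear in Ref.~\cite{BT}, and local
comparison of sandpile odometers in Ref.~\cite{PS}. The choice of scale
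in (E) is the pigeonhole argument familiar from regularity lemmas.

\medskip

We first describe both models by single-grain moves, following the
stack and half-toppling constructions of Ref.~\cite{RS}. Each site has a
capacity $\sigma(x)\in\{0,1\}$ and is stable if $z(x)\le\sigma(x)$. It
also has a stack of independent instructions. An instruction consists of
a uniform neighbor and an independent loss mark, present with
probability $\epsilon$. A {\em move} at $x$ reads the next instruction,
takes a grain from $x$ and, if there is no mark, gives it to the
neighbor.

In the Manna model the capacities start at $1$ and each move flips
$\sigma(x)$, so a toppling is a pair of moves. In ARW each instruction
also supplies a new independent capacity, equal to $1$ with probability
$\lambda/(1+\lambda)$, and the initial capacities have the same law. The
capacity then records whether a sleep attempt precedes the next jump.
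A move is {\em legal} if its site is unstable. We also use forced moves,
which may be illegal and may make heights negative. A {\em state} is any
assignment of integer heights and of capacities.

An {\em odometer} $u$ is a nonnegative integer function, and $z_u$
denotes the heights after $u(x)$ moves at each $x$. We call $u$ stable at
$x$ if $x$ is then stable, and legal if it comes from a finite sequence
of legal moves. For a cube $Q$, let $\partial Q$ be its outer boundary
and $\bar Q=Q\cup\partial Q$. Stability on $Q$ involves only the stacks
in $\bar Q$.

Stability at $x$ is preserved if we lower $z(x)$, lower $u$ at the
neighbors of $x$, or add loss marks. Hence a minimum of odometers is
stable at $x$ if one that attains the minimum at $x$ is. We also have
the least action principle \cite{RS,FLP}: for $v$ legal and $u$ stable on
$Q$,
\begin{equation}
v\le u\ \text{on }\partial Q\quad\Longrightarrow\quad v\le u\ \text{on }Q.
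\label{lap}
\end{equation}
Indeed, the first move of $v$ to exceed $u$ would be made at a stable
site. In particular, the result of stabilizing a finite system does not
depend on the order of the legal moves.

Let $Q_n=\{-n,\dots,n\}^d$, let $P$ be the average over nearest
neighbors, and put $\Delta=P-1$ and $\Delta_\epsilon=\Delta-\epsilon P$.
Constants $C,c$ may depend on parameters that are held fixed, but never
on the scale or the state. We write $\gamma_n$ for any quantity bounded
by $C\exp(-cn^{1/5})$.

We use some standard potential theory \cite{potential}. On a cube $Q$ of
side $O(n)$, the Dirichlet Green function $G_Q=(-\Delta)^{-1}$ satisfies
$G_Q(x,y)\le Cn$ and $\mathrm{dist}(x,\partial Q)^2\le G_Q1(x)\le Cn^2$.
If $|\Delta f|\le B$ on $x+Q_r$, then
\begin{equation}
|\nabla f(x)|\le C\,(r^{-1}\max|f|+Br),\qquad
|f(x)|\le C\,(\mathrm{mean}\,|f|+Br^2),
\label{interior}
\end{equation}
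where $\nabla$ is the lattice gradient, and the maximum and mean are
over $x+\bar Q_r$.

\medskip

The first step controls the noise in the instructions.

(A) {\em Fix $A$. Let $\epsilon\le A/n^2$ and let $Q$ have side at most
$An$. Make moves, legal or not, at sites chosen without looking at unread
instructions. Except with probability $\gamma_n$, as long as $u\le An^2$
on $\bar Q$,}
\begin{equation}
z_u=z+\Delta_\epsilon u-\Delta R\ \text{ on }Q,\qquad |R|\le n^{8/5}.
\label{noise}
\end{equation}

To see this, take a deterministic $f$ with
\begin{equation}
\max|f|\le Cn,\qquad (f,-\Delta f)\le Cn,\qquad (f,f)\le Cn^3,
\label{test}
\end{equation}
where $(f,g)=\sum_xf(x)g(x)$. Then $(f,z_u-z-\Delta_\epsilon u)$ is a
martingale with increments at most $Cn$. A move at $y$ has conditional
variance at most $(2d)^{-1}\sum_{y'\sim y}[f(y')-f(y)]^2+\epsilon f(y)^2$.
The variances therefore sum to at most
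$An^2[2(f,-\Delta f)+\epsilon(f,f)]\le Cn^3$. By Freedman's inequality
\cite{Freedman}, the absolute value of the martingale reaches
$r=n^{8/5}$ with probability at most
$2\exp[-cr^2/(n^3+nr)]=\gamma_n$. The functions $f=G_Q(x,\cdot)$ satisfy
Eq.~(\ref{test}), and a union bound over $x$ gives (A) with
$R=G_Q(z_u-z-\Delta_\epsilon u)$.

There is also a global version. Let
$\mathcal G=(-\Delta_\epsilon)^{-1}$ on an open cube or a dissipative
torus, and suppose that $\mathcal G1\le Cn^2$ and
$\mathcal G(x,x)\le Cn$. If heights $0\le z\le A$ stabilize to $g$ with
odometer $u$, then for each $x$
\begin{equation}
\Pr\big(|u(x)-\mathcal G(z-g)(x)|>n^{8/5}\big)\le\gamma_n .
\label{global}
\end{equation}
As in Ref.~\cite{LBG}, keep moving the grains after stabilization until
all are lost. The grains perform independent killed walks, so the total
number of moves at $x$ is a sum of independent local times, with mean
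$\mathcal Gz(x)$. The number made after stabilization is conditionally
such a sum, with mean $\mathcal Gg(x)$. For a grain starting at $y$, the
$r$th moment of the local time is at most
$r!\,\mathcal G(x,y)\mathcal G(x,x)^{r-1}$. Bernstein's inequality for
the two sums gives Eq.~(\ref{global}).

\medskip

We next define two pinning probabilities for the conservative model.
Let $0<\delta\le1$. A state on $Q_\ell$ is {\em $(\zeta,\delta)$-light}
if $z+\Delta f\le\zeta$ on $Q_\ell$ for some
$f:\bar Q_\ell\to[0,\delta\ell^2]$. It is {\em $(\zeta,\delta)$-heavy} if
$z+\Delta f\ge\zeta$ for some such $f$. With $u$ ranging over odometers
on $\bar Q_\ell$, set
\begin{align}
q(\ell,\zeta,\delta)&=\sup_{\text{light states}}
\Pr(\text{no $u$ with $0\le u\le4\delta\ell^2$ is stable on $Q_\ell$}),\\
p(\ell,\zeta,\delta)&=\sup_{\text{heavy states}}
\Pr(\text{some $u$ with $\ell\le u\le\delta\ell^2$ is stable on $Q_\ell$}).
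\end{align}
Note that $q$ is nondecreasing in $\zeta$.

The quantity $q$ also controls curved interfaces. Let $n$ be large,
$\ell\le n$, $\delta\ell^2\ge3n^{8/5}$ and $\epsilon\le A/n^2$. Let
$\phi:\bar Q_\ell\to[0,An^2]$ be deterministic, with
$z+\Delta_\epsilon\phi\le\zeta$ on $Q_\ell$. Force the odometer
$\lceil\phi\rceil$. By (A), with the rounding error absorbed in $R$, the
resulting state is $(\zeta,\delta)$-light except with probability
$\gamma_n$. The unread instructions are fresh, and their marks only help
stability. Thus
\begin{equation}
\Pr(\text{no $u$ with $\phi\le u\le\phi+4\delta\ell^2+1$ is stable on
$Q_\ell$})\le q(\ell,\zeta,\delta)+\gamma_n .
\label{lift}
\end{equation}
We will bend interfaces using the well
\begin{equation}
W_\ell(x)=\sum_{k=1}^d\max(|x_k|-\ell/2,0)^2 .
\end{equation}
It vanishes for $|x|_\infty\le\ell/2$, is at least $\ell^2/4$ on
$\partial Q_\ell$, is at most $d\ell^2$ on $\bar Q_\ell$, and has
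$\Delta W_\ell\le1$.

The second step shows that the microscopic details of the state do not
matter. It relies on the randomness of the toppling rule.

(B) {\em For fixed $\zeta$ and $\delta$, we have
$p(\ell,\zeta,\delta)+q(\ell,\zeta,\delta)\le1+o(1)$ as
$\ell\to\infty$.}

Take a heavy state with heights $z$ and a light state with heights $z'$.
Then $z'+\Delta\psi\le z$ on $Q_\ell$ for some $\psi$ with values in
$[0,2\delta\ell^2]$. In the light copy, force moves at sites of $Q_\ell$
where the height exceeds $z$, for as long as there are any. At every
stage the odometer $v$ satisfies $z'_v\ge z$ on $\{v>0\}$. By
Eq.~(\ref{noise}), $\Delta(v-R-\psi)\ge0$ on this set, so the maximum
principle gives $v\le2\delta\ell^2+2\ell^{8/5}$. The cap in (A), taken
with $n=\ell$ and $A=3$, is therefore never reached. Except with
probability $\gamma_\ell$, the procedure ends with $z'_v\le z$ on
$Q_\ell$.

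We now make the capacities agree on $Q_\ell$ without changing the
difference between the heights. For ARW it suffices to make one move at
each site, with the same instruction in both copies.

For the Manna model, go through the sites $y\in Q_\ell$ in order of
increasing first coordinate. If the capacities differ at $y$, put
$x=y+e_1$ and $y'=y+2e_1$, using auxiliary stacks outside $\bar Q_\ell$
if needed. In each copy, make a move at $x$ and then a move where that
grain lands. Couple these uniform two-step paths by the bijection that
exchanges $x\to y\to x$ with $x\to y'\to x$ and fixes all others. Repeat
until an exchange occurs, which has probability $1/(2d^2)$ per trial.
Identical paths affect both copies equally. The exchanged paths leave the
heights unchanged and toggle the agreement of capacities exactly at $y$
and $y'$. This repairs $y$, while $y'$ comes later or lies outside
$Q_\ell$. Except with probability $\gamma_\ell$, the whole sweep uses at
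most $\ell$ moves at any site.

Give the two copies identical instructions from then on. Let
$v_1\le\ell$ and $v_2\le3\delta\ell^2$ be the odometers used so far in the
heavy and light copies. If $u$ is stable for the heavy state and
$\ell\le u\le\delta\ell^2$, then $u-v_1+v_2$ is stable for the light
state and lies in $[0,4\delta\ell^2]$. This proves (B).

We define the threshold by
\begin{equation}
\zeta_*=\sup\{\zeta:\ q(\ell,\zeta,\delta)\to0\text{ as }\ell\to\infty
\text{ for every }\delta\in(0,1]\}.
\end{equation}
The first part of the proof of (B), with $z\equiv0$, shows that
$\zeta_*\ge0$. The third step is a finite-size criterion.

(C) {\em There is $c_0\in(0,1)$, depending only on $d$, such that for
fixed $\zeta,\delta$ and all large $\ell$,}
\begin{equation}
q(\ell,\zeta,\delta)\le C\ell^{-c}\ \text{ if }\zeta<\zeta_*,\qquad
q(\ell,\zeta,\delta)>c_0\ \text{ if }\zeta>\zeta_*+40\delta .
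\label{criterion}
\end{equation}

Put $S=16d$ and $N=(2S^2+3)^d$. Let $\ell$ be large, with
$\delta\ge\ell^{-1/4}$. We claim that for $\delta/2\le\delta'\le1$ and
$S\ell\le\ell'\le S^2\ell$,
\begin{equation}
q(\ell',\zeta-20\delta,\delta')\le N^2q(\ell,\zeta,\delta)^2+\gamma_\ell ,
\label{rg}
\end{equation}
with $\gamma_\ell$ uniform in the other parameters.

Take a $(\zeta-20\delta,\delta')$-light state on $Q_{\ell'}$, with its
function $f$. Extend $f$ by zero, and choose the heights outside
$Q_{\ell'}$ so low that $z+\Delta f\le\zeta-20\delta$ everywhere. Choose
at most $N$ points $x_i\in\ell\mathbb Z^d$ so that each
$x\in\bar Q_{\ell'}$ has $|x-x_i|_\infty\le\ell/2$ for some $i$. Apply
Eq.~(\ref{lift}) on $x_i+Q_\ell$, with $n=\ell$ and
$\phi_i=f+20\delta W_\ell(\cdot-x_i)$.

Suppose that all the odometers $u_i$ exist, and let $u(x)$ be the
minimum of those defined at $x$. Then $u\le f+4\delta\ell^2+1$ on
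$\bar Q_{\ell'}$, whereas $u_i\ge f+5\delta\ell^2$ on the boundary of its
own cube. The minimum at $x$ is therefore attained by a $u_i$ that is
stable at $x$ and defined at all its neighbors. Hence $u$ is stable on
$Q_{\ell'}$.

This attempt fails with probability at most $Nq+\gamma_\ell$, and it
involves only the instructions up to level $f+25d\delta\ell^2$. Make a
second attempt with every $\phi_i$ raised by $25d\delta\ell^2$. In each
cube, the instructions above the new forced odometer are independent of
those below it and of the first attempt. So both attempts fail with
probability at most $Nq(Nq+\gamma_\ell)+\gamma_\ell$. Either attempt, if
successful, gives $0\le u\le f+30d\delta\ell^2\le4\delta'\ell'^2$. This
proves Eq.~(\ref{rg}).

Let $c_0=1/(4N^2)$, and suppose that $q(\ell,\zeta,\delta)\le c_0$ for
one sufficiently large $\ell$. Iterate Eq.~(\ref{rg}) with
$\ell_j=S^j\ell$, $\delta_j=2^{-j}\delta\ge\ell_j^{-1/4}$, $\zeta_0=\zeta$
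and $\zeta_{j+1}=\zeta_j-20\delta_j$. Since
$\gamma_{\ell_j}\le2^{-j-2}c_0$, induction gives
$q(\ell_j,\zeta_j,\delta_j)\le2^{-j}c_0$. The intervals
$[S\ell_j,S^2\ell_j]$ cover all large $\ell'$. One more use of
Eq.~(\ref{rg}) thus gives
$q(\ell',\zeta-40\delta,\delta')\le C\ell'^{-c}$ for every fixed
$\delta'$, and in particular $\zeta-40\delta\le\zeta_*$. This is the
second part of Eq.~(\ref{criterion}). For the first part, start the
iteration at a density between $\zeta$ and $\zeta_*$, with a small enough
$\delta$.

We can now show that the system in (I) fixates if $\zeta<\zeta_*$. Choose
$b\in(0,1]$ with $\zeta+b<\zeta_*$. By Bernstein's inequality,
$F=G_{Q_\ell}(z-\zeta)$ satisfies $|F|\le\ell^{8/5}$ except with
probability $\gamma_\ell$. Given $z$, apply Eqs.~(\ref{lift}) and
(\ref{criterion}) with $\phi=F+\ell^{8/5}+bW_\ell$ and $\delta=b/200$.
With probability at least $1-C\ell^{-c}$, there is an odometer $u_\ell$,
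stable on $Q_\ell$, with
\begin{equation}
u_\ell\ge b\ell^2/4\ \text{ on }\partial Q_\ell,\qquad
u_\ell\le b(\ell/3)^2/4\ \text{ for }|x|_\infty\le\ell/2 .
\end{equation}
By the Borel--Cantelli lemma this holds almost surely for all $\ell=3^j$
with $j$ at least some $j_0$. Any legal odometer $v$ vanishes on
$\partial Q_{3^j}$ for large $j$. Downward induction with
Eq.~(\ref{lap}) gives $v\le u_{3^j}$ on $Q_{3^j}$ for all $j\ge j_0$.
These bounds do not depend on $v$, so the system fixates.

It follows that $\zeta_*\le1$. Indeed, for independent heights in
$\{1,2\}$ with mean above one, Eq.~(\ref{global}) shows that the odometer
of the open cube $Q_n$ diverges at the origin.

\medskip

The fourth step shows that a shape corresponding to the wrong density is
obstructed with probability bounded below.

(D) {\em Fix $A$ and $a\in(0,1]$. Let $n$ be large,
$n^{9/10}\le\ell\le n^{19/20}$ and $\epsilon\le A/n^2$. Fix a state and a
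function $\phi:\bar Q_\ell\to[n^2/A,An^2]$. Suppose that
$z+\Delta_\epsilon\phi-\zeta_*$ is at least $a$ throughout $Q_\ell$, or at
most $-a$ throughout $Q_\ell$. Then there is an event of probability at
least $c_0/2$, depending only on the stacks in $\bar Q_\ell$, on which no
legal odometer that is stable on $Q_\ell$ satisfies}
\begin{equation}
|u-\phi|\le a\ell^2/400\ \text{ on }\bar Q_\ell .
\label{tube}
\end{equation}

Put $\delta=a/100$, and note that $\epsilon\ell^2\to0$ and
$n^{8/5}=o(\ell^2)$. In the first case, force
$v=\lceil\phi-\delta\ell^2/2\rceil$. Then reveal only the loss marks of
the next $\lfloor\delta\ell^2\rfloor$ instructions at each site, and let
$k(x)$ count those at the neighbors of $x$. Each $G_{Q_\ell}k(x)$ is a sum
of independent terms in $[0,C\ell]$, with mean
$O(\epsilon\ell^4)=o(\ell^2)$. By Chernoff's bound,
$\max G_{Q_\ell}k=o(\ell^2)$ with probability $1-o(1)$. Together with
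(A), this shows that the heights $z_v-k$ are
$(\zeta_*+a/2,\delta)$-heavy with probability $1-o(1)$.

If $u$ is stable and obeys Eq.~(\ref{tube}), then
$\ell\le u-v\le\delta\ell^2$. Moreover $u-v$ is stable for the heights
$z_v-k$ with the remaining marks erased, because erasing them brings at
most $k(x)$ extra grains to $x$. Since $a/2>40\delta$, (B) and (C) show
that such an odometer exists with probability at most $1-c_0+o(1)$.

In the second case, apply Eq.~(\ref{lift}) to
$\phi+aW_\ell/2-a\ell^2/16$, with $\zeta=\zeta_*-a/4$. With probability
$1-o(1)$ we obtain a stable $u'$ with $u'\ge\phi+a\ell^2/16$ on
$\partial Q_\ell$ and $u'(0)\le\phi(0)-a\ell^2/50$. A legal $u$ obeying
Eq.~(\ref{tube}) would lie below $u'$ on the boundary and above it at the
origin, contrary to Eq.~(\ref{lap}). This proves (D).

The fifth step is deterministic and counts shapes. At scale $\ell$, pack
$Q_n$ with $J=\lfloor(2n+1)/(4\ell+1)\rfloor^d$ disjoint {\em cells}
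$x_i+Q_{2\ell}$. A {\em template} is a family of functions $\psi_i$ such
that $\Delta\psi_i$ equals a constant $\mu_i$ on cell $i$.

(E) {\em Fix $A$ and $\eta>0$. For large $n$ there are boundedly many
scales $\ell\in[n^{9/10},n^{19/20}]$, each with a list of at most
$e^{\eta J}$ templates, with the following property. If $|v|\le An^2$ on
$\bar Q_{2n}$ and $|\Delta v|\le A$ on $Q_{2n}$, then some listed template
satisfies, in all but $\eta J$ of its cells,}
\begin{equation}
|v-\psi_i|\le\eta\ell^2\ \text{ on }x_i+\bar Q_\ell,\qquad
|\mathrm{mean}_{\,\text{cell }i}\,\Delta v-\mu_i|\le\eta .
\label{fit}
\end{equation}

In this proof $C$ depends only on $A$ and $d$. Multiply $v$ by a smooth
cutoff on scale $n$, equal to one on $Q_{n+1}$ and to zero for
$|x|_\infty>3n/2$. Regard the product $\tilde v$ as a function on the
torus with sites $Q_{2n}$. By Eq.~(\ref{interior}),
$|\Delta\tilde v|\le C$. Let $\|\cdot\|$ be the root mean square on this
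torus. Expand $\tilde v$ in real orthonormal eigenfunctions of $-\Delta$,
with coefficients $\alpha_k$ and eigenvalues
$\Lambda_1\le\Lambda_2\le\cdots$. Since $\Lambda_k+n^{-2}$ is comparable
to $k^{2/d}n^{-2}$,
\begin{equation}
\sum_kk^{4/d}\alpha_k^2\le Cn^4 .
\label{energy}
\end{equation}

Let $K$ be a large integer, and take the scales
$\ell=K^{2j}\lceil n^{9/10}\rceil$ with $1\le j\le K^8$. The bands
$n/(K\ell)<k^{1/d}\le Kn/\ell$ are disjoint, so one of them contributes
at most $Cn^4K^{-8}$ to Eq.~(\ref{energy}). Use that scale and put
$M=\lfloor(n/K\ell)^d\rfloor$. Treating this band and the higher modes
separately gives
\begin{equation}
\sum_{k>M}\alpha_k^2\le CK^{-8}(K\ell)^4+C(\ell/K)^4\le C\ell^4K^{-4}.
\end{equation}
Discard these modes, and round $\alpha_1,\dots,\alpha_M$ toward zero to
integer multiples $t_k\ell^2K^{-2}M^{-1/2}$. The resulting function
$\psi$ satisfies
\begin{equation}
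\|\tilde v-\psi\|\le C\ell^2K^{-2},\qquad
\|\nabla\Delta\psi\|\le C\Lambda_M^{1/2}\le C/(K\ell).
\label{approx}
\end{equation}

By Eq.~(\ref{energy}), $\sum_{k\le M}K^{-8}(k/M)^{4/d}t_k^2\le CM$. The
number of possible $\psi$ is therefore at most
\begin{equation}
e^{CM}\prod_{k\le M}\sum_{t\in\mathbb Z}e^{-K^{-8}(k/M)^{4/d}t^2}
\le e^{CM}\prod_{k\le M}CK^4(M/k)^{2/d}\le(CK^4)^M,
\end{equation}
where we used $M^M/M!\le e^M$. As $M\le CK^{-d}J$, this is below
$e^{\eta J}$ for large $K$.

To turn $\psi$ into a template, let $\mu_i$ be the mean of $\Delta\psi$
on cell $i$, and put $\psi_i=\psi+G_{\text{cell }i}(\Delta\psi-\mu_i)$.
Then $\Delta\psi_i=\mu_i$. The Green operator has norm at most $C\ell^2$.
By the Poincar\'e inequality, the root mean square of $\psi_i-\psi$ on
the cell is thus at most $C\ell^3$ times that of $\nabla\Delta\psi$. By
Eq.~(\ref{approx}), the mean square of $v-\psi_i$, averaged over cells, is
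at most $C\ell^4K^{-2}$. In all but $CJ/K$ cells its root mean square is
therefore at most $\ell^2K^{-1/2}$.

In such a cell, take a smooth cutoff $\chi$ that vanishes on the outer
layer and beyond, and equals one at depths greater than $K^{-1/6}\ell$.
We can arrange $0\le\chi\le1$ and $|\Delta\chi|\le CK^{1/3}\ell^{-2}$. The
identity $(\chi,\Delta v-\mu_i)=(\Delta\chi,v-\psi_i)$ and the bound
$|\Delta v|\le A$ show that $\mu_i$ is within $CK^{-1/6}$ of the mean of
$\Delta v$. In particular $|\Delta(v-\psi_i)|\le C$. Now
Eq.~(\ref{interior}), with $r=\lfloor\theta\ell\rfloor$, gives
$|v-\psi_i|\le C(\theta^{-d}K^{-1/2}+\theta^2)\ell^2$ on
$x_i+\bar Q_\ell$. Choosing first $\theta$ small and then $K$ large proves
(E).

The last step combines (D) and (E). It says that a region which has been
active for long enough comes to rest at density $\zeta_*$.

(F) {\em Fix $A$ and $a\in(0,1]$, and let $\epsilon\le A/n^2$. Stabilize
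a finite system containing $\bar Q_{2n}$, starting from any state with
$0\le z\le A$. Let $u$ be the odometer and $g$ the final heights. Then}
\begin{equation}
\Pr\big(n^2/A\le u\le An^2\text{ on }\bar Q_{2n},\ \
|\mathrm{mean}_{Q_n}\,g-\zeta_*|>a\big)\le C\exp(-cn^{1/10}).
\label{rigid}
\end{equation}

Suppose that this event occurs and that Eq.~(\ref{noise}) holds on
$Q_{2n}$. Put $F=G_{Q_{2n}}z$, which is deterministic, and $v=u-R-F$. Then
$|v|\le Cn^2$, and $\Delta v=g+\epsilon Pu$ is bounded. Apply (E) with
$\eta=ac_0/3200$, and set $\phi_i=\psi_i+F$.

The gradient bound in Eq.~(\ref{interior}), applied to $u-R$, shows that
$u$ varies by $O(n\ell+n^{8/5})$ across a cell. Hence $\epsilon Pu$ is
constant there up to $o(1)$. Let $g_i$ be the mean of $g$ on cell $i$. In
each cell satisfying Eq.~(\ref{fit}) we obtain
\begin{equation}
|u-\phi_i|\le2\eta\ell^2\ \text{ on }x_i+\bar Q_\ell,\qquad
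|z+\Delta_\epsilon\phi_i-g_i|=|\mu_i-\epsilon P\phi_i-g_i|\le2\eta
\ \text{ on }x_i+Q_\ell .
\label{match}
\end{equation}

Call a cell {\em off-critical} if $\phi_i$ meets the hypotheses of (D)
with parameters $2A$ and $a/4$. This is a deterministic property of the
template. Since $g_i$ and $\zeta_*$ lie in $[0,1]$, at least a fraction
$a/2-o(1)$ of the cells have $|g_i-\zeta_*|>a/2$. By Eq.~(\ref{match}),
the template has at least $aJ/3$ off-critical cells, and the obstructing
event of (D) occurs in at most $\eta J$ of them.

For a fixed template these events are independent, since they involve
disjoint sets of stacks. If there are at least $aJ/3$ off-critical cells,
the expected number of obstructions is at least $ac_0J/6$. By Chernoff's
bound, the probability of at most $\eta J$ obstructions is at most
$\exp(-ac_0J/48)$. We sum over the $e^{\eta J}$ templates and over the
scales. Since $J\ge cn^{d/10}$, this proves Eq.~(\ref{rigid}).

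\medskip

To complete (I), with $\zeta_c=\zeta_*$, we must rule out fixation for
$\zeta>\zeta_*$. Removing grains only lowers odometers. We may therefore
truncate the heights at a level $B\ge2$, keeping their mean at least
$\zeta_*+b$ for some $b\in(0,1]$. Condition on the event, of positive
probability, that $z\ge2$ throughout $Q_{n_0}$. The heights remain
independent, with means at least $\zeta_*+b$. Let $u_n$ and $g_n$ be the
odometer and the final heights of the open cube $Q_n$.

For an integer $k$, put $r=\lfloor n/k\rfloor$, and let $E_{n,k}$ be the
event that the following two conditions hold. First,
$|u_n-G_{Q_n}(z-g_n)|\le n^{8/5}$ everywhere. Second, the mean of $z-g_n$
is at least $b-1/k$ on every cube $x+Q_r$ for which $u_n\ge n^2/k$ on
$x+\bar Q_{2r}$. By Eqs.~(\ref{global}) and (\ref{rigid}) and Hoeffding's
inequality, $E_{n,k}$ fails with probability at most
$C\exp(-cn^{1/10})$. The constants depend on $k$ but not on $n_0$. We
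claim that for some $k$ and all large $n$, whatever the heights in
$[0,B]$,
\begin{equation}
E_{n,k}\quad\Longrightarrow\quad u_n(0)/n^2\notin[b/4,b/2].
\label{gap}
\end{equation}

Otherwise there is a sequence of counterexamples with $k\to\infty$ and
$n/k\to\infty$. By the first condition and Eq.~(\ref{interior}), a
subsequence of the functions $u_n(\lfloor nx\rfloor)/n^2$ converges
locally uniformly on $(-1,1)^d$. The limit $w\ge0$ has
$w(0)\in[b/4,b/2]$. Its distributional Laplacian is bounded, so $w$ is
continuously differentiable. The second condition gives
$\nabla^2w\le-2db$ on $\{w>0\}$.

Let $r_0\le1$ be the radius of the largest open ball about the origin on
which $w>0$. The minimum principle gives $w\ge b(r_0^2-|x|^2)$ on this
ball, so $r_0^2\le1/2$. Hence $w$ vanishes at a point of the bounding
sphere. That point is an interior minimum, so the gradient vanishes there
too. This contradicts the lower bound and proves Eq.~(\ref{gap}).

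Now take $n_0$ so large that, with positive probability, $E_{n,k}$ holds
for all $n\ge n_0$. Since $z-g_{n_0}\ge1$ on $Q_{n_0}$, we then have
$u_{n_0}(0)>bn_0^2/2$. By Eq.~(\ref{lap}), $u_n(0)$ is nondecreasing in
$n$, so $u_n(0)/n^2$ cannot jump down across the interval in
Eq.~(\ref{gap}). Thus $u_n(0)\to\infty$ with positive probability.
Fixation is a translation invariant event for an independent field, so
its probability is zero. This proves (I).

\medskip

We turn to (II). The fully occupied stable configuration can be reached
from every other, so the driven chain has a unique stationary law. The
operators that add a grain at a given site and stabilize commute with one
another. Each of them therefore maps the stationary law to a stationary
law, that is, to itself. We may thus sample it by adding two grains to
every site of a stationary configuration and stabilizing. In this
stabilization $2\le z\le3$ and $1\le z-g\le3$. We may assume that $m$ is
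large.

On the open cube, take $n=\lfloor\theta L\rfloor$ with $\theta$ small.
Boundedly many disjoint translates of $Q_n$, centered at distance at least
$4n$ from the boundary, cover all but a fraction $a/2$ of the sites. By
Eq.~(\ref{global}), $\mathcal G1-n^{8/5}\le u\le3\mathcal G1+n^{8/5}$
everywhere, except with probability $\gamma_n$. This gives the odometer
bounds in Eq.~(\ref{rigid}) for each translate, and Eq.~(\ref{main})
follows.

On the torus, let $\Gamma$ be the inverse of $-\Delta$ on functions of mean
zero, extended by zero on constants. It satisfies
$\sum_y|\Gamma(x,y)|\le C_1L^2$ and $|\Gamma(x,y)|\le CL$, so
$\Gamma(x,\cdot)$ obeys Eq.~(\ref{test}) with $n=L$. Fix an integer
$H\ge12C_1$, and put $n=\lfloor m/10\rfloor$.

Suppose first that $\epsilon\ge1/(2HL^2)$. Then $\mathcal G1=1/\epsilon$
is comparable to $n^2$. The return probability of the walk after $t$
steps is at most $C(t^{-1/2}+L^{-1})$, so $\mathcal G(x,x)\le Cn$. By
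Eqs.~(\ref{global}) and (\ref{rigid}), each translate of $Q_n$ has density
within $a/2$ of $\zeta_c$, except with probability $C\exp(-cn^{1/10})$. If
$|\zeta_L-\zeta_c|>a$, at least a fraction $a/2$ of the translates violate
this. Markov's inequality gives Eq.~(\ref{main}).

For $\epsilon<1/(2HL^2)$ the total odometer may be too large for (F), so
we use only the last $T_0=HL^{d+2}$ moves. Always move an unstable site of
greatest height. Then all heights stay in $[0,4]$, with at most one equal
to $4$. Between $L^d$ and $3L^d$ grains are lost. Hence, except with
probability $C\exp(-cL^d)$, the total number $T$ of moves satisfies
\begin{equation}
T_0\le L^d/(2\epsilon)\le T\le6L^d/\epsilon .
\end{equation}

Fix $t\le6L^d/\epsilon$ and condition on the first $t$ moves. Let $z$ now
denote the heights at that time, $u$ the odometer counted from then on, and
$\bar u$ its spatial mean. As long as $u\le2HL^2$ we have
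$\epsilon Pu\le1$. The martingale bound in (A) then gives, except with
probability $\gamma_L$,
\begin{equation}
|u-\bar u|\le|\Gamma(z-z_u-\epsilon Pu)|+L^{8/5}
\le5C_1L^2+L^{8/5}\le HL^2/2 .
\end{equation}
During the next $T_0$ moves $\bar u\le HL^2$, so the cap is not reached.
If $T=t+T_0$, the final odometer therefore lies in $[HL^2/2,3HL^2/2]$, and
(F) applies to every translate of $Q_n$. Thus
\begin{equation}
\Pr(T=t+T_0,\ |\zeta_L-\zeta_c|>a)\le C\exp(-cL^{1/10}).
\end{equation}
Summing over $t$ and using $1/\epsilon\le\exp(L^{1/20})$ completes the
proof of (II).

\medskip

Finally, we return to avalanches on the torus with $\epsilon=L^{-\kappa}$.
Let $s$ be the number of moves in a stationary avalanche, and $k$ the
number of grains lost. Stationarity gives $\langle k\rangle=1$. Wald's
identities give the balance condition $\epsilon\langle s\rangle=1$ used in
Ref.~\cite{ALVZ}, and also $\langle(k-\epsilon s)^2\rangle=1-\epsilon$.
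Counting grains gives $k\le L^d+1$. Applying Eq.~(\ref{main}) before and
after the avalanche improves this to $k\le2aL^d+1$, except with a
probability smaller than any power of $L$. Since $a$ is arbitrary,
$\langle k^2\rangle=o(L^d)$, and so
\begin{equation}
\langle s^2\rangle/\langle s\rangle
\le(2\langle k^2\rangle+2)/\epsilon=o(L^{d+\kappa}).
\end{equation}
The scaling form of Ref.~\cite{ALVZ}, with avalanche exponent
$1<\tau_s<2$, makes this ratio of order $L^{\kappa/(2-\tau_s)}$. It can
therefore hold only if
\begin{equation}
\kappa<d\,\frac{2-\tau_s}{\tau_s-1}.
\end{equation}
Grain counting alone gives the non-strict inequality. For $d=2$ and the
reported value $\tau_s=1.28$, the bound is about $5.1$. It does not
exclude the two values of $\kappa$ simulated there.

In conclusion, slow driving takes the Manna model and activated random
walks to the critical density of their absorbing state transition in
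every dimension. The limit is the same for open boundaries and for every
power-law decay of the bulk dissipation. Our argument does not determine
the critical exponents, establish a scaling form for avalanches, or treat
a finite driving rate.

\end{document}
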